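\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cyc}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fl}{\mathcal{F}}
\newcommand{\mass}[1]{{\mathbf M}(#1)}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rstr}{\,\llcorner\,}

\begin{document}

\title{The volume spectrum for integral cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a theorem of Gromov and Guth, the $p$-widths of a compact Riemannian $n$-manifold, taken with respect to $k$-cycles modulo $2$, grow like $p^{(n-k)/n}$. The upper bound comes from the cancellation of overlapping sheets, which is not available for oriented cycles. In this paper we prove the theorem for cycles with integer coefficients, in all dimensions and codimensions in which the widths are defined. We obtain it from a deformation result which applies to arbitrary families of integral cycles. This result also yields the Weyl law for integral cycles in Euclidean domains, and a linear mass bound for homotopies between families.

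\subsection{Statement of the main results}

Let $1\le k\le n-1$ and put $c:=n-k$. For a Riemannian $n$-manifold $U$ without boundary, compact or not, we denote by $\cyc_k(U)$ the group of integer rectifiable $k$-currents of finite mass which have no boundary in $U$. If $U$ is the interior of a manifold with boundary, these play the role of relative cycles. A \emph{family} is a map from a finite polyhedron to $\cyc_k(U)$ which is continuous for the mass norm. Homotopies are understood in the same sense.

\begin{thm}\label{thm:compression}
There are a constant $C(n)$ and, for every closed Riemannian $n$-manifold $M$, a number $P_0(M)$ such that the following holds. Let $P\ge P_0(M)$, let $\dim X\le P$, and let $F:X\to\cyc_k(M)$ be a family of null-homologous cycles. Put
\[
 L:=C(n)\vol(M)^{\frac kn}P^{\frac{n-k}{n}}.
\]
Then there is a homotopy $(F_t)_{t\in[0,1]}$ with $F_0=F$ such that, for all $x$ and $t$,
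\[
 \mass{F_1(x)}\le L\qquad\text{and}\qquad \mass{F_t(x)}\le C(n)\mass{F(x)}+L.
\]
\end{thm}

The number $L$ depends neither on the homotopy class of $F$ nor on the masses and multiplicities of its members. Families in another homology class are treated by subtracting a fixed cycle.

If $U$ is connected and oriented, then every family $F:X\to\cyc_k(U)$ has a fundamental class $\lambda(F)\in H^c(X;\Z)$; see Section~\ref{sec:currents}. Fix a field $\F$ and assume that
\begin{equation}\label{eq:field}
 c\text{ is even,}\qquad\text{or}\qquad c\ge 3\text{ is odd and $\F$ has characteristic }2.
\end{equation}
In all other cases $\lambda(F)^2$ vanishes over $\F$.

\begin{defn}
A family $F:X\to\cyc_k(U)$ is a $p$-sweepout if $\lambda(F)^p\ne0$ in $H^{pc}(X;\F)$. The $p$-width $\omega_p(U)$ is the infimum of $\max_x\mass{F(x)}$ over all $p$-sweepouts.
\end{defn}

For the use of the mass norm in this definition compare \cite[Section 2]{LMN}. Our upper bounds hold a fortiori if all flat continuous sweepouts are admitted.

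\begin{thm}\label{thm:spectrum}
Assume \eqref{eq:field}. There are positive constants $a=a(n,k,\F)$ and $b=b(n)$ with the following properties.
\begin{enumerate}
\item[(i)] If $U$ is the interior of a compact connected oriented Riemannian $n$-manifold with possibly empty boundary, then
\[
 a\vol(U)^{\frac kn}\le\liminf_{p\to\infty}\frac{\omega_p(U)}{p^{(n-k)/n}}
 \le\limsup_{p\to\infty}\frac{\omega_p(U)}{p^{(n-k)/n}}\le b\vol(U)^{\frac kn}.
\]
\item[(ii)] If $\Omega\subset\R^n$ is bounded, open and connected, and $\partial\Omega$ has measure zero, then
\[
 \lim_{p\to\infty}\frac{\omega_p(\Omega)}{p^{(n-k)/n}}=a\vol(\Omega)^{\frac kn}.
\]
\end{enumerate}
\end{thm}

In particular, for $c\ge2$ and oriented $M$, the value of $L$ in Theorem~\ref{thm:compression} is optimal for large $P$ up to a dimensional factor.

For cycles modulo $2$ the order of growth is due to Gromov \cite{Gr1,Gr2} and Guth \cite{Gu}. Liokumovich, Marques and Neves \cite{LMN} proved the Weyl law modulo $2$ for hypersurfaces, and in all codimensions for Euclidean domains. On manifolds, the case $k=1$ was settled in \cite{GL} for $n=3$ and by Staffa \cite{St} for all $n$. The remaining cases are treated in the recent preprint \cite{WL}.

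Over $\Z$ the Lusternik--Schnirelmann arguments of \cite{Gr2,Gu,LMN} work without change, and we use them in Section~\ref{sec:applications}. What was missing is the upper bound. Guth's construction pushes a cycle into the skeleton of a grid, and the order of the coefficient group then bounds the multiplicities. Nothing bounds them over $\Z$. Moreover, continuous fillings of a contractible family of integral cycles of bounded mass may need arbitrarily large mass \cite{GL}. In special cases, for instance if $n$ and $k$ are both even, complex algebraic cycles give efficient sweepouts. Apart from constructions of this kind we know of no earlier upper bound of the right order.

We do not prove that the limit in (i) exists. Thus the Weyl law for integral cycles on general manifolds, which is recorded as open for $c=2$ in \cite{Sh}, is obtained here only up to the factor $b/a$.

\subsection{Outline of the proof of Theorem~\ref{thm:compression}}

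The method is the decomposition with which Wenger \cite[Section 5]{We} passes from weak to flat convergence. He selects balls by a stopping rule for the mass, slices the cycle along their boundaries, and fills the slices with little mass. This splits off cycles of small diameter, and the procedure is repeated with the remainder. We carry it out simultaneously for all members of a family. We fix a scale $r$ and subdivide the cubes of side $r$ until each piece carries mass at most about $r^k$. Two difficulties arise.

First, the slices of an integral cycle need not have cheap fillings, as a plane of high multiplicity shows. We therefore approximate $F(x)$, at the scale of the stopping cubes, by the boundary of a real cellular chain which depends continuously on $x$. Rounding its coefficients gives a null-homotopic family of integral cycles. After this family is subtracted, the cycle is small in the flat norm in every stopping cube, and its slices can be filled cheaply. The use of rounding is borrowed from quantitative topology; see \cite{CDMW}.

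Second, the slices and their fillings cannot be chosen continuously. We choose them at the vertices of a fine triangulation of $X$, and pass from one choice to another one cube at a time, in the spirit of Pitts \cite{Pi}. At most $P$ cubes are in transition at any parameter. By the stopping rule each of them costs about $r^k$.

Together the two steps halve the mass, up to an error of order $r^{k-n}+Pr^k$. These are the same two terms as in Guth's estimate. We choose $r\approx P^{-1/n}$ and iterate.

\medskip

Section~\ref{sec:currents} collects what we need about currents. In Section~\ref{sec:paths} we construct the paths and the selections used for the transitions. Theorem~\ref{thm:compression} is proved in Section~\ref{sec:compression}, and Section~\ref{sec:applications} contains its consequences, including Theorem~\ref{thm:spectrum}.

\section{Currents and sweepouts}\label{sec:currents}

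We refer to \cite{Fe} for normal and integral currents. Normal currents have real coefficients, and $\|T\|$ is the mass measure of $T$. Up to the end of Section~\ref{sec:compression}, currents in $\R^N$ have compact support, $1\le k\le N-1$, and $C$ denotes constants which depend only on $N$. For compact $Y\subset\R^N$ we write $\cyc_k(Y)$ for the integral $k$-cycles supported in $Y$.

Distances are measured in the maximum norm, and $A^\rho$ is the closed $\rho$-neighborhood of $A$. Cubes are closed and parallel to the axes. A cube $Q$ has side length $r_Q$, and $tQ$ denotes the \emph{open} concentric cube of side length $tr_Q$. An \emph{$s$-cellular} chain is a finite linear combination of cells of the grid $s\Z^N$.

Besides slicing and the cone construction we use the deformation theorem \cite[4.2.9]{Fe} in the following form. Every integral cycle $A$ can be written as
\begin{equation}\label{eq:deformation}
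 A=A'+\partial H,\qquad \mass{H}\le Cs\,\mass{A},
\end{equation}
where $A'$ and $H$ are integral, $A'$ is $s$-cellular, and both are supported within distance $Cs$ of the support of $A$. For real coefficients there is a well-known linear version, based on Whitney forms.

\begin{lem}\label{lem:linear}
For $s>0$ there are linear operators $\Pi_s$ and $\Lambda_s$ on normal currents, of degree $0$ and $1$, such that:
\begin{enumerate}
\item[(i)] $\Pi_sT$ is $s$-cellular, and $\Pi_sT=T$ if $T$ is $s$-cellular;
\item[(ii)] $\partial\Pi_s=\Pi_s\partial$ and $T-\Pi_sT=\partial\Lambda_sT+\Lambda_s\partial T$;
\item[(iii)] $\|\Pi_sT\|(A)+s^{-1}\|\Lambda_sT\|(A)\le C\|T\|(A^s)$ for every open set $A$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $s=1$, and we define the adjoint operators on smooth forms. Fix a smooth function $\psi\ge0$ with compact support in $(0,1)$ and integral $1$. On $\R$ put
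\[
 \Pi^*(h\,dt):=\Big(\int_j^{j+1}h\Big)\psi(t-j)\,dt\quad\text{on }[j,j+1],\ j\in\Z.
\]
For a function $f$, let $\Pi^*f$ be the primitive of $\Pi^*df$ which agrees with $f$ on $\Z$. Put $\Lambda^*f:=0$ and $(\Lambda^*\omega)(t):=\int_0^t(\omega-\Pi^*\omega)$ for a $1$-form $\omega$. Then $\mathrm{id}-\Pi^*=d\Lambda^*+\Lambda^*d$, and $\Lambda^*\omega$ vanishes on $\Z$.

On $\R^N$ let $\Pi_i^*$ and $\Lambda_i^*$ act in the $i$-th variable, with the usual signs, and set
\[
 \Pi^*:=\Pi_1^*\cdots\Pi_N^*,\qquad \Lambda^*:=\sum_i\Pi_1^*\cdots\Pi_{i-1}^*\Lambda_i^*.
\]
Telescoping gives (ii). The form $\Pi^*\omega$ is determined by the integrals of $\omega$ over the cells and has the same integrals, which gives (i). On each cube of the grid, $\Pi^*\omega$ and $\Lambda^*\omega$ are bounded by $C$ times the maximum of $|\omega|$ on that cube. This gives (iii).
\end{proof}

We now recall the fundamental class. By Almgren's theorem \cite{Al}, the space $\cyc_k(S^n)$ with the flat topology is weakly equivalent to $K(\Z,c)$. Its homotopy group $\pi_c$ is generated by the family of parallel cubes $[0,1]^k\times\{x\}$, $x\in[0,1]^c$, in $S^n=[0,1]^n/\partial[0,1]^n$. Let $\iota\in H^c(\cyc_k(S^n);\Z)$ be the dual class. We also need the following fact from \cite{Al}; see also \cite[Section 2]{GL}.
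\begin{equation}\label{eq:small}
\parbox{0.85\textwidth}{There is $\delta(n)>0$ such that every family in $\cyc_k(S^n)$ of dimension at most $n$ and mass at most $\delta(n)$ is null-homotopic in the flat topology.}
\end{equation}

Let $U$ be connected and oriented. Choose a smooth map $\pi:U\to S^n$ of degree one which is equal to the base point outside a compact set. Then $\pi_\#$ maps $\cyc_k(U)$ to $\cyc_k(S^n)$, and we put $\lambda(F):=(\pi_\#F)^*\iota$. By Hopf's theorem any two choices of $\pi$ are homotopic with compact support, so $\lambda(F)$ does not depend on $\pi$. In particular, it does not change if the cycles $F(x)$ are restricted to a connected open subset of $U$.

\section{Paths and selections}\label{sec:paths}

\subsection{Paths of cycles}

The next lemma is a simple case of the interpolation technique of Almgren and Pitts \cite{Al,Pi}.

\begin{lem}\label{lem:path}
Let $B\subset\R^N$ be compact and convex, and let $Z\in\cyc_k(B)$. There is a mass continuous path $\gamma_Z:[0,1]\to\cyc_k(B)$ from $0$ to $Z$ with $\mass{\gamma_Z(t)}\le6\mass{Z}$ for all $t$.
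\end{lem}

\begin{proof}
Let $\eta>0$. We first find a finite sequence in $\cyc_k(B)$ from $0$ to $Z$ whose steps have mass at most $\eta$ and whose terms have mass at most $2\mass Z+\eta$.

Let $Z^t$ be the image of $Z$ under the homothety of ratio $t\in[0,1]$ about a point of $B$. Since $\|Z\|$ has no atoms and $\mass{Z^t}=t^k\mass Z$, there is $\rho>0$ such that every $\|Z^t\|$ gives mass at most $\eta/3$ to every cube of side $\rho$. For $t<t'$ we have $Z^{t'}-Z^t=\partial S$, where $S$ is an integral current in $B$ whose mass tends to $0$ uniformly with $t'-t$. Thus, if $t'-t$ is small, the hyperplanes of a suitable translate of the grid $\rho\Z^N$ cut $S$ in slices of total mass at most $\eta/3$. We may assume that they are null sets for $\|S\|$, $\|Z^t\|$ and $\|Z^{t'}\|$. If $Q_1,Q_2,\dots$ are the cubes of this grid which meet $B$, then the cycles
\[
 Z^t+\partial\big(S\rstr(Q_1\cup\dots\cup Q_i)\big)
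\]
lead from $Z^t$ to $Z^{t'}$ and satisfy the required bounds. Finitely many such sequences join $Z^0=0$ to $Z$.

Now let $\eta_j:=2^{-j}\mass Z$, and start with the sequence for $Z$ and $\eta_1$. Between consecutive terms $Z',Z''$ of the $j$-th sequence insert $Z'$ plus the sequence for $Z''-Z'$ and $\eta_{j+1}$. The new terms lie within distance $3\eta_j$ of $Z'$. Parametrize these sequences by dividing each parameter interval into at least two equal parts. We obtain a uniformly continuous map on a dense subset of $[0,1]$, with masses at most $6\mass Z$. It extends to $[0,1]$ because $\cyc_k(B)$ is complete for the mass norm.
\end{proof}

\subsection{Selections with few transitions}

The following construction is folklore.

\begin{lem}\label{lem:selection}
Let $X$ be a finite simplicial complex of dimension at most $P$, and let $I$ be a finite set. There are continuous functions $\varphi_{i,v}:X\to[0,1]$, indexed by $i\in I$ and the vertices $v$ of $X$, such that for every $x\in X$:
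\begin{enumerate}
\item[(i)] $\sum_v\varphi_{i,v}(x)=1$ for every $i$;
\item[(ii)] $\varphi_{i,v}(x)=0$ unless $v$ is a vertex of the smallest simplex containing $x$;
\item[(iii)] at most $2P$ of the numbers $\varphi_{i,v}(x)$ lie in $(0,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I=\{1,\dots,q\}$ and order the vertices. Cut $[0,1]$ into consecutive intervals $J_v(x)$ whose lengths are the barycentric coordinates of $x$. Let $\varphi_{i,v}(x)$ be $q$ times the length of $J_v(x)\cap[\frac{i-1}q,\frac iq]$. There are at most $P$ cut points in $(0,1)$. An interval $[\frac{i-1}q,\frac iq]$ with $j$ cut points in its interior contributes no number in $(0,1)$ if $j=0$, and $j+1\le2j$ such numbers otherwise.
\end{proof}

\section{Reducing the mass of a family}\label{sec:compression}

Throughout this section $\eps$ is a negative power of $2$ which is smaller than a suitable constant depending only on $N$. The constants $C$ do not depend on $\eps$. Theorem~\ref{thm:compression} will follow by iterating the next result.

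\begin{prop}\label{prop:main}
Let $Y\subset\R^N$ be compact, let $r>0$, and let $n_r$ be the number of cubes of the grid $r\Z^N$ which meet $Y^r$. Let $P\ge1$ and $\dim X\le P$. Let $F:X\to\cyc_k(Y)$ be a family such that every $F(x)$ bounds an integral current in $Y$. Put
\[
 E:=\eps^{-N-1}(n_r+P)r^k.
\]
Then there is a homotopy $F_t:X\to\cyc_k(Y^{3r})$ with $F_0=F$ such that $F_t(x)-F(x)$ bounds in $Y^{3r}$ and
\[
 \mass{F_t(x)}\le C\big(\mass{F(x)}+E\big),\qquad \mass{F_1(x)}\le C\big(\eps\mass{F(x)}+E\big).
\]
\end{prop}

\subsection{Splitting off a cycle in one cube}

For a cube $Q$ and a normal $k$-current $G$ we define the local flat seminorm
\[
 \fl_Q(G):=\inf\big\{\|G-\partial u\|(4Q)+r_Q^{-1}\|u\|(4Q):\ u\text{ a normal $(k+1)$-current}\big\}.
\]
Note that $\fl_Q(G)\le\|G\|(4Q)$.

\begin{lem}\label{lem:split}
Let $G$ be an integral $k$-cycle, let $Q$ be a cube, and put
\[
 \beta:=\eps\|G\|(4Q)+\fl_Q(G)+\eps^{-N}r_Q^k.
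\]
There is an integral $k$-cycle $Z$, supported in the closure of $3Q$, such that:
\begin{enumerate}
\item[(i)] $\mass Z\le2\|G\|(4Q)$;
\item[(ii)] $\|G-Z\|\le\|G\|\rstr(\R^N\setminus Q)+\nu$ for a measure $\nu$ of total mass at most $C\beta$;
\item[(iii)] $Z$ bounds a normal current of mass at most $Cr_Q\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $u$ with $\|G-\partial u\|(4Q)+r_Q^{-1}\|u\|(4Q)\le\beta$. By slicing there is $B=tQ$, with $1<t<2$, such that $A:=\partial(G\rstr B)$ is integral,
\[
 \mass A\le Cr_Q^{-1}\|G\|(4Q),
\]
and the slice of $u$ along $\partial B$ has mass at most $C\beta$. Then $G':=G\rstr B-\partial(u\rstr B)$ is a normal current with $\partial G'=A$ and $\mass{G'}\le C\beta$. We replace this real filling of $A$ by an integral one.

Let $s:=\eps r_Q$, and translate so that the closure of $3Q$ is a subcomplex of the grid $s\Z^N$. Write $A=A'+\partial H$ as in \eqref{eq:deformation}, so that $\mass H\le C\beta$. The real cellular chain $\zeta:=\Pi_s(G'-H)$ has boundary $A'$ and mass at most $C\beta$. Since $\eps$ is small, all these currents are supported in the closure of $3Q$. This cube is contractible. Hence it contains an integral cellular chain $\alpha$ with $\partial\alpha=A'$, and a real cellular chain $\xi$ with $\partial\xi=\zeta-\alpha$. Let $\xi'$ be obtained by rounding down the coefficients of $\xi$. Then
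\[
 S:=H+\alpha+\partial\xi'=H+\zeta-\partial(\xi-\xi')
\]
is an integral current with boundary $A$. As the cube has at most $C\eps^{-N}$ cells, we have $\mass S\le C\beta$.

If $\mass S>\mass{G\rstr B}$, replace $S$ by $G\rstr B$. Now $Z:=G\rstr B-S$ satisfies (i), and (ii) holds with $\nu:=\|S\|$. Finally, $Z=\partial(u\rstr B)+(G'-S)$, and the cone over the cycle $G'-S$ gives (iii).
\end{proof}

\subsection{Stopping cubes}

We now fix the data of Proposition~\ref{prop:main} and write
\[
 \mu_x:=\|F(x)\|,\quad m(x):=\mass{F(x)},\quad \tau:=\eps^{-N-1}r^k,\quad e(x):=\eps m(x)+E.
\]
Thus $P\tau\le e(x)$. A cube of level $\ell\ge0$ is a cube of the grid $r_\ell\Z^N$, where $r_\ell:=2^{-\ell}r$. If $\ell\ge1$, its parent $\hat Q$ is the cube of level $\ell-1$ containing it.

The measures $\mu_x$ have no atoms and form a compact set for the total variation norm. So there is $\ell_0$ such that $\mu_x(100Q)\le\tau$ for all $x$ and all cubes $Q$ of level $\ell_0$. Let $\cQ$ be the finite set of cubes of level at most $\ell_0$ which lie in a cube of level $0$ meeting $Y^r$.

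Put $\tau_\ell:=(1+\frac{\ell}{\ell_0+1})\tau$. For $Q\in\cQ$ of level $\ell$ define $\theta_Q:X\to[0,1]$ by
\[
 \theta_Q(x):=\begin{cases}0&\text{if }\mu_x(100Q)\le\tau_\ell,\\ 1&\text{if }\mu_x(100Q)\ge\tau_{\ell+1},\end{cases}
\]
and by linear interpolation in between. These functions are continuous, and they vanish at level $\ell_0$. If $r_{Q'}<r_Q$ and $\dist(Q,Q')\le20r_Q$, then $100Q'\subset100Q$. Since the thresholds increase with the level, it follows that
\begin{equation}\label{eq:monotone}
 r_{Q'}<r_Q,\quad \dist(Q,Q')\le20r_Q,\quad\theta_{Q'}(x)>0\quad\Longrightarrow\quad\theta_Q(x)=1.
\end{equation}

For $0<t\le\frac12$, let $\cS_t(x)$ be the set of all $Q\in\cQ$ such that $\theta_Q(x)\le1-t$ and either $Q$ has level $0$ or $\theta_{\hat Q}(x)\ge t$. We call the cubes in $\cS_{1/8}(x)$ \emph{active} at $x$.

\begin{lem}\label{lem:cubes}
For every $x\in X$ the following hold.
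\begin{enumerate}
\item[(i)] The cubes in $\cS_{1/2}(x)$ cover $Y^r$.
\item[(ii)] If $Q$ is active, then $\mu_x(10Q)\le2\tau$.
\item[(iii)] If $Q,Q'$ are active and $10Q\cap10Q'\ne\emptyset$, then their levels differ by at most one. In particular, for each $Q$ there are at most $C$ such cubes $Q'$.
\item[(iv)] We have $\eps^{-N}\sum r_Q^k\le Ce(x)$, where the sum runs over all $Q\in\cQ$ which have level $0$, or are active, or satisfy $\theta_Q(x)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), follow a nested chain of cubes containing a given point, and stop at the first one with $\theta_Q(x)\le\frac12$. Part (ii) holds because $\theta_Q(x)<1$. If in (iii) the level of $Q'$ exceeded that of $Q$ by two or more, then \eqref{eq:monotone}, applied to $Q$ and $\hat Q'$, would give $\theta_Q(x)=1$.

At each level at most $Cm(x)/\tau$ cubes satisfy $\theta_Q(x)>0$, and every active cube of positive level has such a parent. Since $k\ge1$, the sum in (iv) is at most $C(n_r+m(x)/\tau)r^k$. Now use the definition of $\tau$.
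\end{proof}

We give the cube $r_\ell(z+[0,1]^N)$ the color $(\ell\bmod2,\ z\bmod10)$, and number the colors from $1$ to $J:=2\cdot10^N$. By (iii), for distinct cubes $Q$ of the same color which are active at the same point, the sets $10Q$ are disjoint.

\subsection{Subtracting a real approximation}

\begin{lem}\label{lem:subtract}
For every $x$ there is a normal $k$-cycle $D(x)$, supported in $Y^r$, such that for all $Q$ active at $x$
\begin{equation}\label{eq:D}
 \|D(x)\|(4Q)\le C_1\mu_x(10Q),\qquad \fl_Q(D(x))\le C\eps\mu_x(10Q),
\end{equation}
where $C_1=C_1(N)$. Moreover, $F$ is homotopic in $\cyc_k(Y^r)$, through cycles of mass at most $C(m(x)+e(x))$, to a family $G^0$ with
\[
 \mass{G^0(x)-D(x)}\le Ce(x).
\]
\end{lem}

\begin{proof}
Write $T=F(x)$ and $s_\ell:=\eps r_\ell$, and let $\Pi_\ell,\Lambda_\ell$ be the operators of Lemma~\ref{lem:linear} at scale $s_\ell$.

Since $T$ bounds in $Y$, the cycle $\Pi_0T$ bounds a real $s_0$-cellular chain in $Y^{s_0}$. Such chains form a finite-dimensional space. We can therefore choose one, $w_0$, which depends linearly on $T$. For $1\le\ell\le\ell_0$ put
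\[
 H_\ell:=\Pi_\ell\Lambda_{\ell-1}T=\sum_\sigma h_\sigma\sigma,\qquad\text{so that}\qquad \partial H_\ell=\Pi_\ell T-\Pi_{\ell-1}T.
\]
Here $\sigma$ runs over the $(k+1)$-cells of side $s_\ell$ in $Y^r$. For each such cell fix a cube $Q(\sigma)\in\cQ$ of level $\ell$ containing it. Define
\[
 H'_\ell:=\sum_\sigma\theta_{Q(\sigma)}(x)h_\sigma\sigma,\qquad w:=w_0+\sum_{\ell=1}^{\ell_0}H'_\ell,\qquad D(x):=T-\partial w.
\]

Let $Q$ be active of level $j$, and let $\sigma$ be a cell of side $s_\ell$, $\ell\ge1$, which meets $10Q$. If $\ell\le j-2$, then $\theta_{Q(\sigma)}(x)=1$, by \eqref{eq:monotone} and because $\theta_{\hat Q}(x)>0$. If $\ell>j$, then $\theta_{Q(\sigma)}(x)=0$, by \eqref{eq:monotone} and because $\theta_Q(x)<1$. With $i:=\max\{j-2,0\}$ we conclude that, in $10Q$,
\[
 D(x)=T-\Pi_iT-\sum_{i<\ell\le j}\partial H'_\ell=\partial\Big(\Lambda_iT-\sum_{i<\ell\le j}H'_\ell\Big).
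\]
The sums have at most two terms. For these, Lemma~\ref{lem:linear} gives
\[
 \|H'_\ell\|(5Q)\le Cs_\ell\,\mu_x(10Q),\qquad \|\partial H'_\ell\|(4Q)\le C\mu_x(10Q),
\]
where the second inequality follows from the first because $H'_\ell$ is cellular. The same lemma bounds $\Pi_iT$ and $\Lambda_iT$, and \eqref{eq:D} follows. By Lemma~\ref{lem:cubes} (i) and (iii) we also get $\mass{D(x)}+\mass{\partial w}\le Cm(x)$.

Write $w=\sum_\sigma a_\sigma(x)\sigma$, a finite sum over cells of all the sizes $s_\ell$. The coefficients $a_\sigma$ are continuous on $X$. For $y\in\R$ put
\[
 \Gamma_\sigma(y):=\lfloor y\rfloor\partial\sigma+\gamma_{\partial\sigma}(y-\lfloor y\rfloor),
\]
where $\gamma_{\partial\sigma}$ is the path in $\cyc_k(\sigma)$ given by Lemma~\ref{lem:path}. Then $\Gamma_\sigma$ is a mass continuous path of integral cycles, $\Gamma_\sigma(0)=0$, and $\mass{\Gamma_\sigma(y)-y\,\partial\sigma}\le7\mass{\partial\sigma}$. Set
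\[
 V_t(x):=\sum_\sigma\Gamma_\sigma(ta_\sigma(x)).
\]
If $a_\sigma(x)\ne0$, then $\sigma$ has side $s_0$ or $\theta_{Q(\sigma)}(x)>0$. A cube of level $\ell$ contains at most $C\eps^{-N}$ cells of side $s_\ell$. Hence Lemma~\ref{lem:cubes} (iv) shows that $\mass{V_t(x)-t\,\partial w}\le Ce(x)$. The required homotopy is $F-V_t$.
\end{proof}

\subsection{Splitting off cycles in a family}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $A_j(x)$ be the union of the cubes in $\cS_{1/2}(x)$ of color at most $j$. For $j=0,\dots,J$ we construct families $G^j$ and measures $\nu_j(x)$ such that
\begin{align}
 \|G^j(x)\|&\le\|D(x)\|\rstr(\R^N\setminus A_j(x))+\nu_j(x),\qquad \nu_j(x)(\R^N)\le Ce(x),\label{eq:ind1}\\
 \sum_{Q\text{ active}}\fl_Q(G^j(x))&\le Ce(x).\label{eq:ind2}
\end{align}
The measures need not depend continuously on $x$. The constants may grow with $j$, which is harmless because $J$ depends only on $N$. For $j=0$ we take $\nu_0(x):=\|G^0(x)-D(x)\|$ and use Lemmas~\ref{lem:subtract} and \ref{lem:cubes} (iii).

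Suppose that $G:=G^j$ has been constructed, where $j<J$. By \eqref{eq:ind1} we have $\mass{G(x)}\le C(m(x)+e(x))$. Put $\eta:=\tau/\#\cQ$. Triangulate $X$ so finely that
\[
 \mass{G(x)-G(v)}\le\eta\qquad\text{and}\qquad|\theta_Q(x)-\theta_Q(v)|\le\tfrac18\quad\text{for all }Q\in\cQ
\]
whenever $v$ is a vertex of a simplex containing $x$. For such $x$ and $v$,
\begin{equation}\label{eq:nested}
 \cS_{1/2}(x)\subset\cS_{1/4}(v)\subset\cS_{1/8}(x).
\end{equation}
Call a pair $(Q,v)$ \emph{eligible} if $Q\in\cS_{1/4}(v)$ has color $j+1$ and
\[
 \|G(v)\|(4Q)\le(2C_1+2)\tau.
\]
For each eligible pair let $Z_{Q,v}$ be the cycle given by Lemma~\ref{lem:split} for $G(v)$ and $Q$. Let $\gamma_{Q,v}$ be the path from $0$ to $Z_{Q,v}$ in the closure of $3Q$ given by Lemma~\ref{lem:path}. Its members have mass at most $C\tau$. With the functions of Lemma~\ref{lem:selection} for $I=\cQ$, define
\begin{equation}\label{eq:homotopy}
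 G_t(x):=G(x)-\sum_{(Q,v)\text{ eligible}}\gamma_{Q,v}\big(t\varphi_{Q,v}(x)\big),\qquad G^{j+1}:=G_1.
\end{equation}
This is a mass continuous homotopy starting at $G$.

Fix $x$. By \eqref{eq:nested}, every cube $Q$ contributing to the sum is active at $x$, so the corresponding sets $4Q$ are disjoint. The terms with $0<\varphi_{Q,v}(x)<1$ have total mass at most $CP\tau\le Ce(x)$. Let $R$ be their sum at $t=1$. Let $\cC$ be the set of cubes $Q$ which belong to an eligible pair $(Q,v)$ with $\varphi_{Q,v}(x)=1$. For $Q\in\cC$ this vertex $v$ is unique. We write $Z_Q:=Z_{Q,v}$, and we let $\beta_Q$ and $\nu_Q$ be the associated number and measure from Lemma~\ref{lem:split}. Thus
\[
 G^{j+1}(x)=G(x)-\sum_{Q\in\cC}Z_Q-R.
\]
By the choice of the triangulation,
\[
 \beta_Q\le\eps\|G(x)\|(4Q)+\fl_Q(G(x))+\eps^{-N}r_Q^k+2\eta.
\]
Together with \eqref{eq:ind2} and Lemma~\ref{lem:cubes} (iv) this yields
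\begin{equation}\label{eq:beta}
 \sum_{Q\in\cC}\beta_Q\le Ce(x).
\end{equation}

We first verify \eqref{eq:ind1}. For $Q\in\cC$, Lemma~\ref{lem:split} (ii) gives
\[
 \|G(x)-Z_Q\|\le\|G(x)\|\rstr(\R^N\setminus Q)+\nu_Q+2\|G(x)-G(v)\|.
\]
We apply this in each of the disjoint sets $4Q$. By \eqref{eq:beta}, the measure $\|G^{j+1}(x)\|$ is bounded by the restriction of $\|G(x)\|$ to the complement of $\bigcup\cC$, plus a measure of total mass at most $Ce(x)$.

It remains to account for the cubes $Q\in\cS_{1/2}(x)\setminus\cC$ of color $j+1$. Each of them satisfies $\|D(x)\|(4Q)\le2C_1\tau$. For at most $2P$ of them some $\varphi_{Q,v}(x)$ lies in $(0,1)$. For each of the others there is a vertex $v$ with $\varphi_{Q,v}(x)=1$ such that $(Q,v)$ is not eligible. By \eqref{eq:nested} this means that $\|G(v)\|(4Q)>(2C_1+2)\tau$, and \eqref{eq:ind1} then forces $\nu_j(x)(4Q)>\tau$. So there are at most $2P+Ce(x)/\tau$ such cubes altogether, and their union has $\|D(x)\|$-measure at most $Ce(x)$. We include this part of $\|D(x)\|$ in $\nu_{j+1}(x)$ and obtain \eqref{eq:ind1} for $j+1$.

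Next, let $Q'$ be active at $x$. By Lemma~\ref{lem:split} (iii),
\[
 \fl_{Q'}(G^{j+1}(x))\le\fl_{Q'}(G(x))+\|R\|(4Q')+C\sum_{Q\in\cC,\ 4Q\cap4Q'\ne\emptyset}\frac{r_Q}{r_{Q'}}\,\beta_Q.
\]
Summing over $Q'$, and using Lemma~\ref{lem:cubes} (iii) and \eqref{eq:beta}, we obtain \eqref{eq:ind2} for $j+1$. Finally, Lemma~\ref{lem:split} (i) shows that for all $t$
\[
 \mass{G_t(x)}\le\mass{G(x)}+12\sum_{Q\in\cC}\big(\|G(x)\|(4Q)+\eta\big)+Ce(x)\le C(m(x)+e(x)).
\]
This completes the induction.

By Lemma~\ref{lem:cubes} (i), the set $A_J(x)$ contains the support of $D(x)$. Hence $\mass{G^J(x)}\le Ce(x)$. Let $F_t$ be the concatenation of the homotopy of Lemma~\ref{lem:subtract} with the $J$ homotopies \eqref{eq:homotopy}. Then $F_t(x)-F(x)$ is a finite sum of cycles, each supported in a convex subset of $Y^{3r}$, and so it bounds in $Y^{3r}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:compression}}

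By Nash's theorem \cite{Na} we may assume that $M$ is isometrically embedded in $\R^N$, where $N$ depends only on $n$. For all small $r>0$, the nearest point projection $\pi:M^{3r}\to M$ is smooth with differential of norm at most $2$, and $n_r\le C\vol(M)r^{-n}$ for $Y=M$. Choose $P_0(M)$ so large that this applies to
\[
 r:=(\vol(M)/P)^{1/n}
\]
whenever $P\ge P_0(M)$. Then $(n_r+P)r^k\le C\vol(M)^{k/n}P^{(n-k)/n}$.

Fix $\eps=\eps(n)$ such that $2^kC\eps\le\frac12$, where $C$ is the constant of Proposition~\ref{prop:main}. Apply the proposition and push the homotopy forward by $\pi$. We obtain a homotopy in $\cyc_k(M)$ from $F$ to a family $F'$ of null-homologous cycles with
\[
 \mass{F'(x)}\le\tfrac12\mass{F(x)}+L',\qquad L':=C\vol(M)^{\frac kn}P^{\frac{n-k}n}.
\]
The masses along this homotopy are at most $C(\mass{F(x)}+L')$. After $i$ repetitions the mass at $x$ is at most $2^{-i}\mass{F(x)}+2L'$. As $X$ is compact, finitely many repetitions lead to a family of mass at most $3L'$. All the homotopies used have mass at most $C(\mass{F(x)}+3L')$ at $x$. \qed

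\section{Applications}\label{sec:applications}

\subsection{Homotopies of controlled mass}

Our first application is a quantitative complement to Almgren's theorem.

\begin{thm}\label{thm:homotopy}
Let $M$, $P$ and $L$ be as in Theorem~\ref{thm:compression}, and let $\dim X<P$. If two families $X\to\cyc_k(M)$ of null-homologous cycles of mass at most $m$ are homotopic, then they are homotopic through cycles of mass at most $C(n)m+L$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:compression} to a homotopy $H$ between them, regarded as a family on $X\times[0,1]$. Concatenate $t\mapsto H_t(\cdot,0)$, the homotopy $H_1$, and $t\mapsto H_{1-t}(\cdot,1)$.
\end{proof}

\subsection{Existence of sweepouts}

To apply Theorem~\ref{thm:compression} we need mass continuous sweepouts, without any mass bound. For completeness we construct them directly.

\begin{lem}\label{lem:exist}
Let $M$ be closed, connected and oriented, and assume \eqref{eq:field}. For every $p$ there is a $p$-sweepout of $M$ by null-homologous cycles whose parameter space has dimension $pc$.
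\end{lem}

\begin{proof}
The $1$-Lipschitz functions $[0,1]\to[0,1]$ form a complete metric space if $d(u,u')$ is the Lebesgue measure of $\{u\ne u'\}$. Convergence in this metric implies uniform convergence. We claim that there is a continuous path $(u_t)$ in this space from the constant $0$ to the constant $1$.

Let $u,u'$ be $\kappa$-Lipschitz and let $\eta>0$. Put $u^i:=u+\frac iq(u'-u)$ for $0\le i\le q$. Pass from $u^{i-1}$ to $u^i$ through the functions $(1-\chi)u^{i-1}+\chi u^i$, where $\chi$ is a linear ramp of width $\eta/2$ which moves across $[0,1]$ in steps of $\eta/2$. For large $q$ this gives a finite sequence of $(\kappa+\eta)$-Lipschitz functions from $u$ to $u'$. Its steps have length at most $\eta$, and all its terms agree with $u$ on $\{u=u'\}$. Repeated insertion with $\eta=2^{-j}$, $j\ge1$, as in the proof of Lemma~\ref{lem:path}, proves the claim.

For $x\in[0,1]^c$ let $T_x$ be the graph in $[0,1]^n$ of the map
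\[
 [0,1]^k\ni y\longmapsto\big(u_{x_1}(y_1),\dots,u_{x_c}(y_1)\big).
\]
The current $T_x$ depends mass continuously on $x$. Its boundary lies in $\partial[0,1]^n$, and so does $T_x$ itself if $x\in\partial[0,1]^c$.

Identify $[0,1]^n$ with the standard simplex by a bi-Lipschitz map. Write the fundamental cycle of $M$ as $\sum_i\pm\sigma_i$, where the $\sigma_i$ are the $n$-simplices of the barycentric subdivision of a smooth triangulation, with their natural vertex order. Their facets cancel in pairs as parametrized simplices, the $j$-th facet of one against the $j$-th facet of another. Hence $\sum_i\pm\sigma_{i\#}$ annihilates all rectifiable currents in the boundary of the simplex. Therefore
\[
 g(x):=\sum_i\pm\sigma_{i\#}T_x
\]
defines a family on $S^c=[0,1]^c/\partial[0,1]^c$ which vanishes at the base point. In particular, its members are null-homologous. To compute $\lambda(g)$, collapse the complement of one simplex, and deform $u_t$ linearly to the constant $t$. This gives the family of parallel cubes, up to sign, so $\lambda(g)$ generates $H^c(S^c;\Z)$.

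Extend $g$ additively to the symmetric products $SP^q(S^c)$. By the Dold--Thom theorem \cite{DT}, their union is a $K(\Z,c)$ in which $S^c$ generates $\pi_c$. Hence every class in $H^c(X;\Z)$, for any finite polyhedron $X$, is of the form $\lambda(F)$ for a family $F$ of null-homologous cycles.

If $c$ is even, take the generator of $H^c(\mathbb CP^\infty;\Z)$. If $c\ge3$ is odd, take the integral class on $\R P^\infty\times\R P^\infty$ which reduces modulo $2$ to $y^{c-2}z(y+z)=\mathrm{Sq}^1(y^{c-2}z)$, where $y,z$ are the generators of degree one. In both cases all powers are nonzero over $\F$, and we let $X$ be the $pc$-skeleton of a triangulation of a large finite-dimensional stage.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectrum}}

Write $\alpha:=(n-k)/n$. If $U$ is a closed manifold, we apply Theorem~\ref{thm:compression} with $P=pc$ to the sweepouts of Lemma~\ref{lem:exist}. Homotopies preserve $\lambda$, so this gives the upper bound in (i). If there is a boundary, we extend the metric smoothly to the double, with total volume at most $3\vol(U)$, and restrict the sweepouts of the double to $U$.

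The rest of the proof follows the packing argument of \cite{LMN}. If $U_1,\dots,U_q$ are disjoint connected open subsets of $U$, then
\begin{equation}\label{eq:LS}
 \omega_p(U)\ge\sum_i\omega_{p_i}(U_i)\qquad\text{whenever }p\ge\sum_ip_i.
\end{equation}
Indeed, suppose that all members of a family $F$ have mass less than the right-hand side. Then the open sets $X_i:=\{x:\|F(x)\|(U_i)<\omega_{p_i}(U_i)\}$ cover $X$. After a subdivision, $X$ is covered by subcomplexes $X_i'\subset X_i$. The class $\lambda(F)^{p_i}$ vanishes over $\F$ on $X_i'$, by the definition of $\omega_{p_i}(U_i)$. Therefore $\lambda(F)^p=0$.

Let $W$ be the open unit cube. By \eqref{eq:LS} and scaling, $\omega_p(W)\ge j^{n-k}\omega_q(W)$ whenever $p\ge j^nq$. Hence $\liminf_pp^{-\alpha}\omega_p(W)\ge q^{-\alpha}\omega_q(W)$ for every $q$, and so
\[
 a:=\lim_{p\to\infty}p^{-\alpha}\omega_p(W)=\sup_qq^{-\alpha}\omega_q(W)
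\]
exists. It is finite by the upper bound just proved, because $W$ is an open subset of a flat torus. It is positive because \eqref{eq:small}, applied to the $c$-skeleton of the parameter space, gives $\omega_1(W)>0$.

Let $U$ be as in (i), or let $U=\Omega$, and let $\delta>0$. Choose finitely many disjoint open sets $U_i\subset U$ which are $(1+\delta)$-bi-Lipschitz diffeomorphic to open cubes of volumes $v_i$, such that $v:=\sum v_i\ge(1-\delta)\vol(U)$. With $p_i:=\lfloor pv_i/v\rfloor$, inequality \eqref{eq:LS} gives
\[
 \liminf_{p\to\infty}p^{-\alpha}\omega_p(U)\ge(1+\delta)^{-k}a\sum_i(v_i/v)^\alpha v_i^{1-\alpha}=(1+\delta)^{-k}a\,v^{k/n}.
\]
Letting $\delta\to0$, we obtain the lower bounds in (i) and (ii).

For the upper bound in (ii) we may assume that $\overline\Omega\subset W$. Put $V:=\vol(\Omega)$. Choose finitely many disjoint open cubes $W_i\subset W\setminus\overline\Omega$, of volumes $v_i$ and total volume $v$, and put $p_i:=\lfloor pv_i/V\rfloor$. By \eqref{eq:LS},
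\[
 \omega_p(\Omega)\le\omega_{p+\sum p_i}(W)-\sum_i\omega_{p_i}(W_i),
\]
and consequently
\[
 \limsup_{p\to\infty}p^{-\alpha}\omega_p(\Omega)\le aV^{-\alpha}\big((V+v)^\alpha-v\big).
\]
Since $\partial\Omega$ has measure zero, $v$ can be taken arbitrarily close to $1-V$. The right-hand side then tends to $aV^{k/n}$. \qed

\begin{thebibliography}{CDMW}
\bibitem[Al]{Al} F.~J.~Almgren: {\it The homotopy groups of the integral cycle groups}, Topology 1 (1962), 257--299.
\bibitem[CDMW]{CDMW} G.~R.~Chambers, D.~Dotterrer, F.~Manin, S.~Weinberger: {\it Quantitative null-cobordism}, J. Amer. Math. Soc. 31 (2018), 1165--1203.
\bibitem[DT]{DT} A.~Dold, R.~Thom: {\it Quasifaserungen und unendliche symmetrische Produkte}, Ann. Math. 67 (1958), 239--281.
\bibitem[Fe]{Fe} H.~Federer: {\it Geometric Measure Theory}, Springer, 1969.
\bibitem[Gr1]{Gr1} M.~Gromov: {\it Dimension, non-linear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988, 132--184.
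\bibitem[Gr2]{Gr2} M.~Gromov: {\it Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003), 178--215.
\bibitem[Gu]{Gu} L.~Guth: {\it Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009), 1917--1987.
\bibitem[GL]{GL} L.~Guth, Y.~Liokumovich: {\it Parametric inequalities and Weyl law for the volume spectrum}, arXiv:2202.11805.
\bibitem[LMN]{LMN} Y.~Liokumovich, F.~C.~Marques, A.~Neves: {\it Weyl law for the volume spectrum}, Ann. Math. 187 (2018), 933--961.
\bibitem[Na]{Na} J.~Nash: {\it The imbedding problem for Riemannian manifolds}, Ann. Math. 63 (1956), 20--63.
\bibitem[Pi]{Pi} J.~T.~Pitts: {\it Existence and regularity of minimal surfaces on Riemannian manifolds}, Mathematical Notes 27, Princeton University Press, 1981.
\bibitem[Sh]{Sh} T.~Shibata: {\it Symplectic capacities and Weyl laws from Abelian Higgs min max theory}, arXiv:2610.34062.
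\bibitem[St]{St} B.~Staffa: {\it Weyl law for 1-cycles}, arXiv:2410.23192.
\bibitem[We]{We} S.~Wenger: {\it Flat convergence for integral currents in metric spaces}, Calc. Var. Partial Differential Equations 28 (2007), 139--160.
\bibitem[WL]{WL} {\it Weyl law for the $p$-width of $k$-cycles}, preprint, arXiv:2612.08553.
\end{thebibliography}

\end{document}
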